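# Hydrodynamic limit for a massive piston in an ideal gas with arbitrarily many recollisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A piston of mass $M$ separates about $n$ ideal gas particles into two compartments. The motion is Hamiltonian and only the initial state is random. For $M\asymp n^{2/3}$, Chernov, Lebowitz and Sinai derived the hydrodynamic equations of this system for data close to equilibrium, on a time interval in which each particle hits the piston at most twice. They asked what happens afterwards. We prove that the equations remain valid as long as their solution is regular, with no restriction on the number of recollisions or on the size of the data, for all masses with $\log n\ll M\ll n$. We also treat, without velocity cutoff, two Maxwellian gases at equal pressures and different temperatures: on every macroscopic time interval the piston stays in place and conducts no heat. The proof combines Liouville's theorem with a law of large numbers that is uniform over all possible paths of the piston.

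## 1. Introduction

We derive the macroscopic motion of a heavy piston from Newton's laws, over times during which each gas particle may return to the piston many times. The guiding example is a cube of side $L$, filled with about $L^3$ noninteracting particles of unit mass and divided by a movable wall of mass proportional to $L^2$. Only the coordinates normal to the wall matter. After lengths and times are divided by $L$, we are left with about $n=L^3$ points in $(0,1)$. They bounce between the ends of the interval and a point of mass $M\asymp n^{2/3}$, with position $Q_n$ and velocity $W_n$.

### 1.1. Empirical measure and hydrodynamic limit

The gas is described by
$$\mu^n_t=\frac1n\sum_i\delta_{(x_i(t),v_i(t))}.$$
Lebowitz, Piasecki and Sinai [14] predicted that $(Q_n,\mu^n)$ converges to a deterministic pair $(Q,f)$. With $W=\dot Q$, the density solves
$$\partial_tf+v\,\partial_xf=0,\qquad v\mapsto-v\ \text{ at }x=0,1,\qquad v\mapsto 2W(t)-v\ \text{ at }x=Q(t).\tag{1.1}$$
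The piston loses its inertia in the limit. Its velocity is the one that balances the two pressures:
$$\int_{v>W(t)}(v-W(t))^2f_t(Q(t)^-,v)\,dv=\int_{v<W(t)}(v-W(t))^2f_t(Q(t)^+,v)\,dv.\tag{1.2}$$

### 1.2. Existing literature and motivations

**1.2.1. Related regimes.** For a heavy body in an infinite gas, recollisions are negligible in the limit [7, 12]. When the number of particles is fixed and $M\to\infty$, averaging theory applies [17, 19]. Recent results on singular mean-field limits, such as [1, 8], concern pair forces of strength $1/n$. They do not cover hard collisions with a body of vanishing inertia.

**1.2.2. The hydrodynamic regime.** To our knowledge, the only derivation of (1.1)–(1.2) is that of Chernov, Lebowitz and Sinai [4]. They consider piecewise $C^1$ densities that are close to a homogeneous equilibrium and vanish unless $v_{\min}<|v|<v_{\max}$. They prove uniform convergence of $Q_n$ and $W_n$ up to a time close to $2/v_{\max}$, so that each particle returns to the piston at most once. They leave the extension to later times open. Longer times were studied numerically in [3], and at the level of the limit equations in [2].

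The obstacle is that returning particles are no longer independent. The piston relaxes in time $M/n\asymp1/L$, so it is sensitive to their arrival times at this resolution. Its own velocity fluctuations, of order $M^{-1/2}\asymp1/L$, have shifted those arrival times by just as much.

A second motivation is the adiabatic piston problem [15], in which the gases have equal pressures and different temperatures. Kinetic approximations [10, 11] predict that heat passes through the piston only on a time scale much longer than the hydrodynamic one. The velocity cutoffs of [4] exclude this case.

### 1.3. Main lines of proof and organization of the paper

Our use of test functions resembles the propagator method of Luçon and Stannat [16], which is related to [6]. They transport test functions along a one-particle dynamics in a frozen field, and control the empirical measure on a class of functions that contains the singularities of the interaction. Here the field is the path of the piston, and the transported functions record when a particle hits it. Freezing the limiting path would lose the fluctuations described above. We therefore freeze every path that energy conservation allows. The resulting class can be covered by $e^{o(n)}$ brackets, in the sense of empirical process theory [18].

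This is small enough to dispense with independence. By Liouville's theorem, macroscopic convergence at a given time forces the entropy relative to a Poisson gas to be $o(n)$, an idea we take from the relative entropy method [13, 20]. The law of large numbers then holds for all paths at once, including the true one. An energy inequality, which uses Riesz's rising sun argument to handle violent excursions of the piston, identifies the motion for a short time. The argument can then be restarted.

Section 2 states the results and Section 3 studies the limit equations. Section 4 is devoted to the propagator. The two theorems are proved in Sections 5 and 6, and the bracketing estimate in the Appendix.

## 2. Mathematical set-up and main results

### 2.1. The model

Let $\mathcal X=(0,1)\times\mathbb R$. The particles $z_i=(x_i,v_i)\in\mathcal X$ and the piston move freely between collisions. Particles reverse their velocity at the walls $0$ and $1$. When a particle of velocity $v$ meets the piston, of velocity $W^-$, the outgoing velocities are
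$$v'=2U-v,\qquad W^+=2U-W^-,\qquad\text{where }U=\frac{MW^-+v}{M+1}.\tag{2.1}$$
The piston receives the momentum $2(v-U)$ and the energy $2(v-U)U$. Such a collision decreases the velocity of a particle on the left and increases that of a particle on the right.

This system is a billiard in a polytope. Its flow is defined almost everywhere and preserves Lebesgue measure [5].

### 2.2. Notation and assumptions

We write $\langle\mu,\chi\rangle=\int\chi\,d\mu$ and $\kappa=M/n$. The law of the Poisson process of intensity $ng$ on $\mathcal X$ is denoted by $\mathbf P_{ng}$. The following assumptions hold throughout.

**Assumption 2.1 (Mass of the piston).** As $n\to\infty$, $M/\log n\to\infty$ and $\kappa\to0$.

**Assumption 2.2 (Initial state).** The gas has law $\mathbf P_{nf_0}$, where $f_0\ge0$ is bounded and $\int(1+v^2+|\log f_0|)f_0<\infty$. The pair $(Q_n(0),W_n(0))$ is independent of the gas and has a density $\pi_n\le e^{o(n)}$. In probability, $Q_n(0)\to Q_0\in(0,1)$ and $\kappa W_n(0)^2\to0$.

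For instance, the state of the piston may be uniform in a square of side $e^{-\sqrt n}$ around $(Q_0,0)$. The quantity $\langle\mu^n_t,1+v^2\rangle+\kappa W_n(t)^2$ is conserved. We work on the event, of probability tending to one, that it is at most a suitable constant $\mathcal E$.

### 2.3. The hydrodynamic equations

**Definition 2.3.** A *regular solution* on $[0,T^*)$ is a pair $(Q,f)$ with the following properties. The path $Q$ is locally Lipschitz in $(0,1)$, starts from $Q_0$, and has a right-continuous derivative $W$. The density $f_t$ is the image of $f_0$ under the one-particle dynamics (1.1), and has bounded velocity support, locally uniformly in $t$. Finally, for every $t<T^*$:

- **(R1)** $f_t$ vanishes in a neighborhood of $(Q(t),W(t))$.
- **(R2)** $\int\operatorname{Var}_I f_t(\cdot,v)\,dv<\infty$ for $I=(Q(t)-r,Q(t))$ and $I=(Q(t),Q(t)+r)$, for some $r>0$.
- **(R3)** The two sides of (1.2) are equal and positive.

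Condition (R1) is the velocity gap also imposed in [4]. Condition (R2) allows piecewise $C^1$ densities with finitely many rectifiable curves of discontinuity.

Reflection at the piston preserves the flux measure $|v-W(t)|\,dt\,dv$, so the one-particle dynamics preserves Lebesgue measure. By (1.2), the piston does no net work. Hence
$$\int f_t,\qquad\int v^2f_t,\qquad\int f_t\log f_t\qquad\text{are constant.}\tag{2.2}$$

Any two homogeneous even profiles with equal positive pressures, supported in $\{v_1\le|v|\le v_2\}$ with $v_1>0$, give a regular solution for all times. There are also nonstationary regular solutions on arbitrarily long intervals.

**Proposition 2.4.** *Fix $Q_0$ and an even Lipschitz function $\bar f(v)\ge0$, not identically zero, supported in $\{v_1\le|v|\le v_2\}$ with $v_1>0$. There is $c>0$ with the following property. Let $f_0\ge0$ be Lipschitz, supported in the same set of velocities, equal to $\bar f$ at $x=0,Q_0,1$, and such that $\|f_0-\bar f\|_\infty\le\delta\le c$. Then a regular solution exists on $[0,c\log(1/\delta))$.*

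### 2.4. Results

**2.4.1. The case of regular solutions.**

**Theorem 2.5 (Law of large numbers).** *Let $(Q,f)$ be a regular solution on $[0,T^*)$. For every $T<T^*$, in probability,*
$$\sup_{t\le T}|Q_n(t)-Q(t)|\to0,\qquad\int_0^T\big(|W_n-W|\wedge1\big)\,dt\to0,\qquad\mu^n_t\to f_t\ \text{ weakly for each }t\le T.$$

In particular, an instability of a stationary profile, such as the one observed in [3], cannot develop in bounded macroscopic time.

**2.4.2. The Maxwellian case.** Fix a pressure $p>0$ and inverse temperatures $\beta_\pm>0$. Put
$$g_\pm(v)=p\beta_\pm\sqrt{\beta_\pm/2\pi}\;e^{-\beta_\pm v^2/2},\qquad f^Q=g_-\mathbf 1_{x<Q}+g_+\mathbf 1_{x>Q}.$$
Let $nE_-(t)$ and $nE_+(t)$ be the kinetic energies of the left and right gases.

**Theorem 2.6 (Adiabatic piston).** *Let $f_0=f^{Q_0}$. For every $T$, in probability, $\mu^n_t\to f_0$ weakly for each $t\le T$, and*
$$\sup_{t\le T}\Big(|Q_n(t)-Q_0|+|E_-(t)-E_-(0)|+|E_+(t)-E_+(0)|\Big)\to0.$$

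**Remark 2.7.** Our setting differs from that of [4] in two respects that we have not removed. There the piston starts exactly at rest, whereas our use of Liouville's theorem requires an initial density, however concentrated. Also, we obtain convergence of $W_n$ in measure rather than uniformly. We give no rate of convergence, and the case of a moving piston without a velocity gap remains open.

## 3. Local structure and existence of the continuous limit

Fix a regular solution and a time $t_0<T^*$. The *local frame* has its origin at $(t_0,Q(t_0))$ and moves with velocity $W(t_0)$. In this frame we write $f=f_{t_0}$. Let $R\ge1$ bound all speeds of the solution near time $t_0$, in both frames. By (R1), there is $\gamma\in(0,R/4)$ such that $f=0$ for $|x|<r$ and $|v|<4\gamma$, when $r$ is small.

Define the incoming density $g$ on $(-r,r)\times\mathbb R$ as follows. Set $g=f$ where $xv<0$, and extend each $g(\cdot,v)$ across $x=0$ by its one-sided limit. By (R2),
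$$\eta:=\int\operatorname{Var}_{(-r,r)}g(\cdot,v)\,dv\longrightarrow0\qquad\text{as }r\to0.$$
We first choose $r$ small, and then a time step $s\le1$ with $Rs<r/2$. In this section and in Section 5, the constants $c,C$ do not depend on $r$, $s$ or $n$. For $t\le s$, $|x|\le r/2$ and $|u|\le\gamma$, set
$$F(t,x,u)=2\int(v-u)|v-u|\,g(x-vt,v)\,dv.\tag{3.1}$$

**Lemma 3.1.** *For $r$ and then $s$ small enough, the following hold.*

1. *$\partial_uF\le-c$, and $F(t,x,\cdot)$ has a unique zero $\mathcal W(t,x)$. It satisfies $|\mathcal W|\le\varepsilon:=C\eta<\gamma$.*
2. *If $q_1,q_2$ are $\gamma$-Lipschitz and bounded by $r/2$, then*
$$\int_0^s\Big(|\mathcal W(t,q_1)-\mathcal W(t,q_2)|+\int|g(q_1-vt,v)-g(q_2-vt,v)|\,dv\Big)dt\le C\eta\|q_1-q_2\|_\infty.$$
3. *$Q$ is the only $\gamma$-Lipschitz solution on $[0,s]$ of $\dot q=\mathcal W(t,q)$, $q(0)=0$.*

*Proof.* By (R3), $|F(t,x,0)|\le C\eta$ and $\int_{\pm v>0}\inf_xg(x,v)\,dv\ge c$ for small $r$. Since $\partial_uF=-4\int|v-u|g\,dv$, this gives (1).

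For $|v|\ge4\gamma$, the functions $q_j(t)-vt$ are monotone with speed at least $3\gamma$. A given point therefore lies between them during a time at most $C\|q_1-q_2\|_\infty$. Integrating against the variation of $g(\cdot,v)$ bounds the second term in (2). The first term is controlled by the second, thanks to (1).

For small $s$ we have $|W|\le\gamma$ on $[0,s]$. Each particle of the solution then hits the piston at most once, and (1.2) reads $F(t,Q,W)=0$ for almost every $t$. Uniqueness follows from (2) once $C\eta<1$. ∎

*Proof of Proposition 2.4.* Work in the frame of the container. Use steps of a fixed length, too short for a particle of speed $2v_2$ to travel between a wall and the piston.

Suppose that at the start of a step $f$ is Lipschitz on each side and satisfies the reflection conditions. Suppose also that $\|f-\bar f\|_\infty$, $|Q-Q_0|$ and the enlargement of the velocity support are at most a small number $\delta'$. Then the function (3.1) is Lipschitz, $|F(t,x,0)|\le C\delta'$, and $\partial_uF\le-c$. So $\mathcal W$ is Lipschitz and bounded by $C\delta'$, and $\dot Q=\mathcal W(t,Q)$ has a solution with Lipschitz velocity.

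Because of the gap, collision time and velocity are bi-Lipschitz coordinates for the reflected particles. Hence $f$ remains Lipschitz on each side. A reflection changes a speed by at most $2|W|$, so the same hypotheses hold at the end of the step with $C\delta'$ in place of $\delta'$. We can iterate $c\log(1/\delta)$ times. ∎

## 4. Definition and properties of the propagator

### 4.1. A priori estimates

Let $J_i(t)$ be the sum of the absolute values of the momenta given by particle $i$ to the piston during $[t_0,t]$.

**Lemma 4.1.** *Let $s\le1$ and $t\in[t_0,t_0+s]$.*

1. *If $Q_n\in[d,1-d]$ on $[t_0,t_0+s]$, then*
$$d\,J_i(t)\le|v_i(t_0)|+|v_i(t)|+\int_{t_0}^tv_i^2.$$
*Consequently, $\kappa(\sup|W_n|+\operatorname{Var}W_n)\le C(d,\mathcal E)$ on this interval.*
2. *Suppose that at time $t_0$ at least $mn$ particles lie within distance $\rho$ of the piston on each side. If $s^2<m\rho^2/\mathcal E$, then $|Q_n(t)-Q_n(t_0)|\le2\rho$.*

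*Proof.* For a left particle, $x_iv_i$ has derivative $v_i^2$ between collisions and does not jump at the wall. At the piston it drops by $Q_n$ times the momentum transferred. For a right particle, use $(x_i-1)v_i$. This proves the first bound in (1). The second follows by summing over $i$, together with $\kappa W_n^2\le\mathcal E$.

If (2) failed, $mn$ particles would have moved by at least $\rho$. The Cauchy–Schwarz inequality would give $m\rho^2/s\le\mathcal Es$. ∎

### 4.2. Test functions transported along a frozen path

Work in any Galilean frame, with time origin at $t_0$. Fix $R\ge1$, and let $[u]$ be the truncation of $u$ to $[-2R,2R]$. Let $\mathcal Q_n(A)$ be the set of continuous piecewise affine paths $q:[0,s]\to[-A,A]$ such that
$$\sup|\dot q|+\operatorname{Var}\dot q\le A/\kappa.$$
By Lemma 4.1, the true path belongs to such a set as long as the piston stays away from the walls.

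A *test function* $\phi(\tau,v,u)$ is a function that is continuous on each of the two boxes $[0,s]\times\{0\le\pm v\le R\}\times[-2R,2R]$. For $z=(x,v)$, let $\tau$ be the first time at which the line $x+v\tau$ meets $q$. Define the *propagator*
$$P^q_t\phi(z)=\phi\big(\tau,v,[\dot q(\tau^-)]\big)\,\mathbf 1\{\tau\le t,\ |v|\le R,\ v\,(q(0)-x)>0\}.$$

Let $\overline\lambda(\tau)$ and $\underline\lambda(\tau)$ be the supremum and the infimum of the slopes $\frac{q(\tau)-q(\tau')}{\tau-\tau'}$ over $0\le\tau'<\tau$. Up to a null set, the velocities of the lines that first meet $q$ at time $\tau$ form the set
$$\mathcal V(\tau)=\{0<v\le R:\ v>\overline\lambda(\tau)\}\cup\{-R\le v<0:\ v<\underline\lambda(\tau)\}.$$
The change of variables $x=q(\tau)-v\tau$ gives
$$\langle g,P^q_t\phi\rangle=\int_0^t\!\!\int_{\mathcal V(\tau)}|v-\dot q|\,\phi(\tau,v,[\dot q])\,g(q-v\tau,v)\,dv\,d\tau.\tag{4.1}$$
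We also have the rising sun inequalities
$$\int_0^t(\dot q-v)\mathbf 1_{\overline\lambda\ge v}\,d\tau\ge0,\qquad\int_0^t(v-\dot q)\mathbf 1_{\underline\lambda\le v}\,d\tau\ge0.\tag{4.2}$$
Indeed, for $\xi=q-v\tau$, the integral of $\dot\xi$ over $\{\overline\lambda<v\}\cap[0,t]$ equals $\min_{[0,t]}\xi-\xi(0)$, which is at most $\xi(t)-\xi(0)$. The second inequality is symmetric.

**Lemma 4.2 (Brackets).** *Let $\phi$ be Lipschitz on each box. There are $\epsilon_n\to0$ and a partition of $\mathcal Q_n(A)\times[0,s]$ into $e^{o(n)}$ classes with the following properties. On each class, $q(t)-q(0)$ varies by at most $\epsilon_n$. Each class has two functions $G^\pm$ such that, for all $(q,t)$ in the class,*
$$G^-\le P^q_t\phi\le G^+,\qquad|G^\pm|\le\|\phi\|_\infty,\qquad\int(G^+-G^-)\,dz\le\epsilon_n.$$

The proof is given in the Appendix.

### 4.3. A law of large numbers uniform in the path

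**Proposition 4.3.** *Let $(Q,f)$ be a regular solution. Suppose that $\mu^n_{t_0}\to f_{t_0}$ weakly in probability. Then, in probability,*
$$\langle\mu^n_{t_0},v^2\rangle\to\langle f_{t_0},v^2\rangle,\qquad\kappa W_n(t_0)^2\to0,\tag{4.3}$$
*and for every $A$ and every test function $\phi$,*
$$\sup_{q\in\mathcal Q_n(A),\ t\le s}\big|\langle\mu^n_{t_0}-f_{t_0},P^q_t\phi\rangle\big|\to0.\tag{4.4}$$

*Proof.* By energy conservation and (2.2), $\langle\mu^n_{t_0},v^2\rangle+\kappa W_n(t_0)^2\to\langle f_{t_0},v^2\rangle$. Lower semicontinuity gives (4.3).

Let $0<\delta<1$. Mollifying $f_{t_0}$ and adding a small multiple of $e^{-v^2}$, we find a continuous $\tilde f>0$ such that $\log\tilde f+v^2$ is bounded and
$$\|\tilde f-f_{t_0}\|_1<\delta,\qquad\int\Big(f_{t_0}\log\frac{f_{t_0}}{\tilde f}-f_{t_0}+\tilde f\Big)<\delta.$$
Set
$$\Lambda_n=\langle\mu^n_0,\log f_0\rangle-\langle\mu^n_{t_0},\log\tilde f\rangle+\int(\tilde f-f_0).$$
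By (2.2) and (4.3), $\Lambda_n$ converges in probability to the last integral above. So $\Lambda_n\le\delta$ with probability tending to one.

The ratio of the density of $\mathbf P_{nf_0}$ at the initial configuration to the density of $\mathbf P_{n\tilde f}$ at the configuration at time $t_0$ is exactly $e^{n\Lambda_n}$. By Liouville's theorem, for every set $\mathcal S$ of gas configurations,
$$\mathbf P\big(\mu^n_{t_0}\in\mathcal S,\ \Lambda_n\le\delta,\ |W_n(t_0)|\le n\big)\le2n\|\pi_n\|_\infty\,e^{n\delta}\,\mathbf P_{n\tilde f}(\mathcal S).\tag{4.5}$$

By approximation and scaling, we may assume that $\phi$ is Lipschitz and $|\phi|\le1$. Fix $a\in(0,1)$. Let $\mathcal S$ be the event that $|\langle\mu-\tilde f,G^\pm\rangle|>a$ for one of the brackets of Lemma 4.2. Bernstein's inequality and a union bound give
$$\mathbf P_{n\tilde f}(\mathcal S)\le e^{-ca^2n+o(n)},$$
where $c$ depends only on $\int f_0$. Choose $\delta<\min(a,ca^2)$. Then (4.5) shows that $\mu^n_{t_0}\notin\mathcal S$ with probability tending to one. Outside $\mathcal S$, the supremum in (4.4) is at most $2a+\|f_0\|_\infty\epsilon_n$. ∎

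### 4.4. The work done by one particle

Let $w$ be a continuous function on $[0,s]$ with $|w|\le\varepsilon\le R$. Define
$$A_i(t)=\sum2(v-U)\big(U-w(\tau)\big),$$
where the sum runs over the collisions of particle $i$ with the piston at times $\tau\le t$. Set
$$\phi_w(\tau,v,u)=2(v-u)(u-w(\tau))+\big(\operatorname{sgn}(v)(2u-v)+\varepsilon\big)_+^2.$$
We write $\phi_0$ for the case $w=0$, $\varepsilon=0$.

Call a particle *incoming* if $v_i(q(0)-x_i)>0$ at time $0$, where $q$ is the true path of the piston. Let $\Delta_i(t)$ be its total change of velocity in collisions with the piston up to time $t$, leaving out the first collision if it is incoming.

**Lemma 4.4.** *Suppose that $\varepsilon\le|v_i(0)|\le R$, and that particle $i$ does not hit both a wall and the piston during $[0,t]$. Then, for large $M$,*
$$A_i(t)\le P^q_t\phi_w(z_i(0))-\tfrac14\Delta_i(t)^2+CR^2/M.\tag{4.6}$$
*Moreover, for $0<v\le R$ and $u\le v$,*
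$$(v-u)\big(\phi_0(v,[u])+[u]^2\big)\le2v^2u.\tag{4.7}$$

*Proof.* Consider a left particle. A collision that lowers its velocity from $v$ to $v'$ contributes at most $\frac12[(v+\varepsilon)^2-(v'+\varepsilon)^2]$ to $A_i$. A sequence of collisions that lowers the velocity from $v$ by a total amount $\Delta$ thus contributes at most
$$(v+\varepsilon)\Delta-\tfrac12\Delta^2\le(v+\varepsilon)_+^2-\tfrac14\Delta^2.$$
If the particle is not incoming, then $v+\varepsilon\le0$ and (4.6) follows.

If it is incoming, apply this bound after its first collision. We get $A_i\le\phi_w(\tau,v_i(0),U)-\frac14\Delta_i^2$. The function $\phi_w$ is increasing in $u\le-2R$, so we may replace $U$ by $[U]$. Finally, $|[U]-[W^-]|\le CR/M$ by (2.1). Right particles are symmetric.

For $-2R\le u\le v$,
$$2v^2u-(v-u)\phi_0=2u^2(2v-u)-(v-u)(2u-v)_+^2\ge(v-u)u^2.$$
For $u<-2R$, we have $\phi_0(v,-2R)+4R^2\le-4R^2$ and $-4R^2(v-u)\le4R^2u\le2v^2u$. This proves (4.7). ∎

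## 5. Law of large numbers for regular solutions

We use the notation of Section 3, with $\varepsilon=C\eta$ as in Lemma 3.1. For a path $q$, define the set of *exceptional times*
$$E=\{\tau\in(0,s]:\ \overline\lambda(\tau)\ge\gamma\ \text{ or }\ \underline\lambda(\tau)\le-\gamma\}.$$
By definition,
$$|q(\tau)-q(\tau')|\le\gamma(\tau-\tau')\qquad\text{if }\tau\notin E,\ \tau'\le\tau.\tag{5.1}$$
The first lemma shows that exceptional times cost energy.

**Lemma 5.1.** *Let $r$ be small enough. For every piecewise affine $q$ with $|q|\le r/2$, every continuous $w$ with $|w|\le\varepsilon$, and every $t\le s$,*
$$\langle g,P^q_t\phi_w\rangle\le\int_{[0,t]\setminus E}(\dot q-w)F(\tau,q,\dot q)\,d\tau-c\,|E\cap[0,t]|.$$

*Proof.* Write $u=\dot q(\tau)$. Let $\Pi_-(\tau)$ and $\Pi_+(\tau)$ be the contributions of $v>0$ and $v<0$ to the inner integral in (4.1).

Outside $E$, the set $\mathcal V$ contains all velocities in the support of $g$, we have $|u|\le\gamma$, and the second term of $\phi_w$ vanishes. Hence $\Pi_-+\Pi_+=(u-w)F(\tau,q,u)$ there.

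Set $g_*(v)=\inf_xg(x,v)$, and
$$p_-=\int_{v>0}2v^2g_*\,dv,\qquad p_+=\int_{v<0}2v^2g_*\,dv.$$
By (R3), $|p_--p_+|\le C\eta$. Fix a small $\theta>0$. When $\eta$ is small, we can choose $\theta_\pm\in[\theta,2\theta]$ with $p_-+\theta_-=p_++\theta_+$. Define
$$B_-(\tau)=\int_{v>0}2v^2g_*(v)(u-v)\mathbf 1_{\overline\lambda\ge v}\,dv+\theta_-(u-\gamma)\mathbf 1_{\overline\lambda\ge\gamma},$$
and define $B_+$ symmetrically. Both vanish outside $E$, and $\int_0^tB_\pm\ge0$ by (4.2). It therefore suffices to prove that $\Pi_-+\Pi_++B_-+B_+\le-c$ on $E$.

For positive $v\in\mathcal V$ we have $u\le v$. Since $\phi_w\le\phi_0+C\eta$, inequality (4.7) gives
$$(v-u)\,\phi_w(\tau,v,[u])\le2v^2u-\tfrac12(v-u)[u]^2+C\eta.$$
In particular the left side is bounded above by a constant. Replacing $g$ by $g_*$ in $\Pi_-$ thus costs at most $C\eta$. For positive $v\notin\mathcal V$, use $2v^2(u-v)\le2v^2u$. Altogether,
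$$\Pi_-+B_-\le(p_-+\theta_-)u+C\eta+
\begin{cases}-\theta_-\gamma,&\overline\lambda\ge\gamma,\\[2pt]-c\min(u^2,|u|)-\theta_-u,&\overline\lambda<\gamma.\end{cases}$$
The second alternative is at most $C\theta^2$ when $\theta$ is small.

The symmetric bound for $\Pi_++B_+$ has the linear term $-(p_++\theta_+)u$, so the two linear terms cancel. On $E$, the first alternative occurs on at least one side. The sum is therefore at most $-\theta\gamma+C\theta^2+C\eta$. Choose $\theta$ small, and then $r$. ∎

Let $\mathcal H(t)$ denote the conclusion of Theorem 2.5 with $T=t$.

**Proposition 5.2.** *If $\mathcal H(t_0)$ holds, then $\mathcal H(t)$ holds for some $t>t_0$.*

*Proof.* Let $q_n$ be the path of the piston in the local frame, and $E_n$ its exceptional set. We abbreviate $\mu^n=\mu^n_{t_0}$. By (R3) and Lemma 4.1, we can choose a deterministic $s$ so that, with probability tending to one, $|q_n|\le r/2$ and $q_n\in\mathcal Q_n(A)$ for a fixed $A$. The piston then stays at a distance $d\ge c$ from the walls.

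Test functions form a separable space. From any subsequence we can therefore extract a further one along which, almost surely, these bounds hold eventually, the convergences at time $t_0$ hold, and (4.3) and (4.4) hold for all $\phi$. We fix such a realization and argue deterministically. Since $q_n(0)\to0$, we may replace $f$ by $g$ when (4.4) is applied to $q_n$.

*Step 1: choice of a comparison velocity.* By (5.1), $q_n$ agrees on $[0,s]\setminus E_n$ with a $\gamma$-Lipschitz function $\tilde q_n$, and $\tilde q_n(0)=q_n(0)$. Along a further subsequence, $\tilde q_n\to\bar q$ uniformly. By Lemma 3.1,
$$w_n:=\mathcal W(\cdot,\tilde q_n)\longrightarrow\bar w:=\mathcal W(\cdot,\bar q)\qquad\text{in }L^1.$$
Fix $\delta>0$, and choose $w\in C^1$ with $|w|\le\varepsilon$ and $\|w-\bar w\|_1\le\delta$. Outside $E_n$,
$$(\dot q_n-w)F(\tau,q_n,\dot q_n)\le-c|\dot q_n-w_n|^2+C|w_n-w|.$$
Lemma 5.1 and (4.4) now give, uniformly in $t\le s$,
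$$\langle\mu^n,P^{q_n}_t\phi_w\rangle\le-cD_n(t)+C\delta+o(1),\tag{5.2}$$
where
$$D_n(t)=|E_n\cap[0,t]|+\int_{[0,t]\setminus E_n}|\dot q_n-w_n|^2\,d\tau.$$

*Step 2: the energy inequality.* By (2.1),
$$\frac1n\sum_iA_i(t)=\frac\kappa2\Big[(\dot q_n-w)^2\Big]_0^t+\kappa\int_0^t(\dot q_n-w)\dot w\,d\tau\ge-o(1).\tag{5.3}$$
The last bound uses (4.3) and $\kappa\sup|\dot q_n|\le C\sqrt\kappa$.

Call a particle *bad* if it hits both a wall and the piston during $[0,s]$, or if initially $|v_i|>R$, or if initially $|x_i|<r$ and $|v_i|<4\gamma$. Call it *good* otherwise. A good particle either satisfies the hypotheses of Lemma 4.4 or never meets the piston, so (4.6) holds for it.

Let $nb$ be the number of bad particles. Let $ne(t)$ be the sum of their squared velocities in the frame of the container, and set $e^*=\sup_{[0,s]}e$. A particle that hits both a wall and the piston satisfies $\int_0^sv_i^2\ge d^2/s$. The other two kinds of bad particles have total number and initial energy $o(n)$, by weak convergence and (4.3). Hence
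$$b+e(0)\le Cs^2e^*+o(1).\tag{5.4}$$

The quantity $A_i$ is Galilean invariant. In the frame of the container it equals the energy lost by the particle, up to an error at most $CJ_i$. By Lemma 4.1, in that frame,
$$A_i(t)\le C\big(1+v_i(0)^2\big)-\tfrac14v_i(t)^2+C\int_0^tv_i^2.$$
Use this bound for the bad particles and (4.6) for the good ones. Together with (5.2)–(5.4), they give
$$cD_n(t)+\frac14e(t)+\frac1{4n}\sum_{\rm good}\Delta_i(t)^2\le Cse^*+C\delta+o(1).$$
Take $s$ so small that $Cs<1/8$. We can then absorb the first term on the right by taking the supremum in $t$. Since $\delta$ is arbitrary,
$$D_n(s)+e^*+b+\frac1n\sum_{\rm good}\Delta_i(s)^2\longrightarrow0.\tag{5.5}$$

*Step 3: convergence of the piston.* Almost everywhere outside $E_n$, the derivative of $\tilde q_n$ is $\dot q_n$. By (5.5) it converges to $\bar w$ in $L^1$. So $\bar q$ solves the equation in Lemma 3.1(3), and $\bar q=Q$. It follows that $\dot q_n\to W$ in measure.

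Every $t\le s/2$ is followed within time $o(1)$ by a nonexceptional time. By (5.1), $q_n\to Q$ uniformly on $[0,s/2]$.

*Step 4: convergence of the gas.* Fix $t\le s/2$. We claim that, for every test function,
$$\langle\mu^n,P^{q_n}_t\phi\rangle\to\langle g,P^Q_t\phi\rangle.\tag{5.6}$$
By Step 3 and Lemma 3.1(2), the part of (4.1) coming from $[0,t]\setminus E_n$ converges to the right side. For $\phi=1$ the whole integral has the same limit, because $q_n\to Q$ uniformly and the lines of $g$ cross $Q$ transversally. Hence the part coming from $E_n$ tends to zero, first for $\phi=1$ and then for every $\phi$. With (4.4), this proves (5.6).

Let $\chi$ be Lipschitz and compactly supported in $\mathcal X$. By (5.5), the value of $\langle\mu^n_{t_0+t},\chi\rangle$ changes by $o(1)$ if we keep only the first piston collision of each incoming particle.

The particles that undergo such a collision contribute $\langle\mu^n,P^{q_n}_t\phi\rangle+o(1)$, where
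$$\phi(\tau,v,u)=\chi\big(Q(\tau)+(2u-v)(t-\tau),\,2u-v\big).$$
Indeed, by (5.6) the truncation of $u$ affects only $o(n)$ of them. The other particles follow the free motion with reflection at the walls. The set of their initial states converges, outside shrinking neighborhoods of an $f$-null set, to the corresponding set for $Q$. Their contribution therefore converges by weak convergence of $\mu^n$. The two limits add up to $\langle f_{t_0+t},\chi\rangle$.

The limit does not depend on the subsequences, so $\mathcal H(t_0+s/2)$ holds. ∎

*Proof of Theorem 2.5.* The statement $\mathcal H(0)$ follows from Assumption 2.2. In view of Proposition 5.2, it remains to show that $\mathcal H(t_1)$ holds if $t_1<T^*$ and $\mathcal H(t)$ holds for all $t<t_1$.

Fix a small $\rho>0$. By (R3), $f_{t_1}$ has positive mass within distance $\rho$ of the piston on each side. The speeds of the solution are bounded. So for all small $s$, the density $f_{t_1-s}$ has at least the same mass within distance $2\rho$ of the piston on each side.

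By Lemma 4.1(2), for $s$ small enough, $Q_n$ moves by at most $4\rho$ on $[t_1-s,t_1]$ with probability tending to one. All particles except at most $(C\rho+o(1))n$ then move freely on this interval. The same holds for the solution, up to a mass $C\rho$. Letting $n\to\infty$, $s\to0$ and $\rho\to0$ gives $\mathcal H(t_1)$. ∎

## 6. Law of large numbers in the Maxwellian case

Fast particles now force us to take time steps of order $1/R$ and to let $R\to\infty$. We therefore need a quantitative estimate for one step. We work in the frame of the container, and the constants $c,C$ do not depend on $R$.

Define the heats received by the two gases,
$$h_\pm(t)=E_\pm(t)-E_\pm(0)\mp p\,\big(Q_n(t)-Q_n(0)\big).$$
Energy conservation gives
$$h_-(t)+h_+(t)+\tfrac\kappa2W_n(t)^2=\tfrac\kappa2W_n(0)^2=o(1).\tag{6.1}$$

The number of particles on each side is conserved. Hence the density of $\mathbf P_{nf^{Q_n(0)}}$ at the initial configuration, divided by that of $\mathbf P_{nf^{Q_n(t)}}$ at the configuration at time $t$, equals $e^{n(\beta_-h_-+\beta_+h_+)}$. Replacing $Q_n(0)$ by $Q_0$ in the first density costs a factor $e^{o(n)}$ in probability. The argument for (4.5) therefore gives the following implication, for any sets $\mathcal S_n^Q$ of gas configurations and any $a>(\beta_-+\beta_+)\delta$:
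$$\sup_Q\mathbf P_{nf^Q}(\mathcal S_n^Q)\le e^{-an+o(n)}\quad\Longrightarrow\quad\mathbf P\big(\mu^n_t\in\mathcal S_n^{Q_n(t)},\ |h_\pm(t)|\le\delta\big)\to0.\tag{6.2}$$

**Proposition 6.1.** *There are positive constants $\sigma,\delta_*,c_1,C_1$ with the following property. Let $R$ be large, $s=\sigma/R$ and $e^{-c_1R^2}\le\delta\le\delta_*$. If $|h_\pm(t_0)|\le\delta$ with probability tending to one, then*
$$\sup_{[t_0,t_0+s]}|h_\pm|\le C_1R^2\delta$$
*with probability tending to one.*

*Proof.* All statements below hold with probability tending to one. We take $t_0$ as the origin of time.

By (6.2) and exponential Chebyshev bounds, for any fixed bounded $\chi$, which may depend on the position of the piston,
$$\big|\langle\mu^n_{t_0}-f^{Q_n(t_0)},\chi\rangle\big|\le C\|\chi\|_\infty\sqrt\delta,\qquad\langle\mu^n_{t_0},v^2\mathbf 1_{|v|>R}\rangle\le C\delta.\tag{6.3}$$
Counting the particles on the left gives $|Q_n(t_0)-Q_0|\le C\sqrt\delta$. For small $\delta_*$ and $\sigma$, Lemma 4.1 then shows that the true path $q$ belongs to some $\mathcal Q_n(A)$, and that it stays at a distance $d\ge c$ from the walls, with $Rs<d$.

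Let $\phi=\phi_0\mathbf 1_{v>0}$ and $\lambda=1/(49R^2)$. Then $\lambda|\phi|\le1$, and $\lambda\phi(v,[u])^2\le[u]^2$ for $u\le v$. Put $p_R=\int_0^R2v^2g_-\,dv$, so that $|p-p_R|\le C\delta$ if $c_1$ is small.

Consider any path $q'\in\mathcal Q_n(A)$ that starts at $Q$ and stays at distance at least $d$ from the walls. By (4.1), (4.7) and (4.2),
$$\big\langle f^Q,P^{q'}_t(\phi+\lambda\phi^2)\big\rangle\le\int_0^R2v^2g_-(v)\int_0^t\dot q'\,\mathbf 1_{\overline\lambda<v}\,d\tau\,dv\le p_R\big(q'(t)-q'(0)\big).$$
We have $e^y-1\le y+y^2$ for $y\le1$. So under $\mathbf P_{nf^Q}$, the upper bracket of $(q',t)$ satisfies
$$\mathbf E\exp\Big(\lambda n\big[\langle\mu,G^+\rangle-p_R(q'(t)-q'(0))\big]\Big)\le e^{o(n)}.$$
A union bound over the classes of Lemma 4.2, followed by (6.2), gives for the true path and all $t\le s$
$$\langle\mu^n_{t_0},P^q_t\phi\rangle\le p\,\big(q(t)-q(0)\big)+CR^2\delta.\tag{6.4}$$

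Take $w=0$, so that $A_i$ is the energy lost by particle $i$. Consider the particles of initial speed at most $R$ that hit both a wall and the piston during the step. Let $nb$ be their number, and $ne_\pm(t)$ the sums of their squared velocities on each side. Set $e^*=\sup(e_-+e_+)$. As in (5.4), $b\le Cs^2e^*$.

Each of these particles satisfies $A_i\le P^q_t\phi(z_i)+CR^2-\frac12v_i(t)^2$ on the left, and the symmetric bound on the right. A particle of initial speed greater than $R$ loses at most its initial energy, which is controlled by (6.3). To all other particles we apply (4.6). With (6.4) and its mirror image, we obtain
$$h_\pm(t_0+t)-h_\pm(t_0)\ge\tfrac12e_\pm(t)-CR^2\delta-C\sigma^2e^*-o(1).$$

Add the two inequalities and use $h_-+h_+\le o(1)$, which follows from (6.1). For small $\sigma$ this gives $e^*\le CR^2\delta$. Hence $h_\pm\ge-CR^2\delta$ throughout the step. The upper bounds follow from (6.1). ∎

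*Proof of Theorem 2.6.* Start from $\delta=e^{-c_1R^2}$ and apply Proposition 6.1 a total of $\lceil TR/\sigma\rceil$ times. With probability tending to one,
$$\sup_{t\le T}|h_\pm(t)|\le(C_1R^2)^{\lceil TR/\sigma\rceil}\,e^{-c_1R^2}.$$
The right side tends to zero as $R\to\infty$. In particular, the condition $\delta\le\delta_*$ holds at every step when $R$ is large. Thus $\sup_{t\le T}|h_\pm|\to0$ in probability.

The first bound in (6.3) now holds at each fixed time for every $\delta>0$. It gives $Q_n(t)\to Q_0$ and $\mu^n_t\to f_0$. Lemma 4.1(2), applied on a fine grid of times, makes the convergence of $Q_n$ uniform. The convergence of $E_\pm$ follows from the definition of $h_\pm$. ∎

## Appendix: Proof of a technical lemma

*Proof of Lemma 4.2.* Divide $[0,s]$ into $m=\lceil sn/\sqrt{M\log n}\,\rceil$ intervals $I_k$ of length $h=s/m$. By Assumption 2.1,
$$m\log n=o(n),\qquad h/\kappa\to0,\qquad hn\to\infty.$$

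To a pair $(q,t)$ we attach the following code:

- the roundings $a_k,b_k\in n^{-2}\mathbb Z$ of $q(kh)$ and $\dot q(kh^+)$;
- numbers $e_k\in n^{-1}\mathbb Z$ with $1/n\le e_k-\operatorname{osc}_{I_k}\dot q<2/n$;
- the index $k_t$ of the interval containing $t$.

All entries are $O(n)$, so there are at most $n^{Cm}=e^{o(n)}$ codes. The classes are the sets of pairs with a given code.

Let $\ell_k$ be the segment $\tau\mapsto a_k+b_k(\tau-kh)$ over $I_k$. For large $n$, on $I_k$,
$$|\dot q-b_k|\le e_k,\qquad|q-\ell_k|\le he_k.$$
Moreover,
$$\sum_khe_k+h\max_k|b_k|\le C\big(h/\kappa+1/n\big)\to0.\tag{A.1}$$
This proves the assertion about $q(t)-q(0)$.

Identify $(x,v)$ with the line $x+v\tau$, and consider only $|v|\le R$. The lines that cross $\ell_k$ have measure at most $2Rh(R+|b_k|)$. Let $Z$ consist of the lines that cross $\ell_{k_t}$, together with those that pass within distance $he_k$ of an endpoint of $\ell_k$ for some $k$. By (A.1), $|Z|\to0$ uniformly in the code. On $Z$, set $G^\pm=\pm\|\phi\|_\infty$.

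A line outside $Z$ meets $q$ during $I_k$ if and only if it crosses $\ell_k$. The code therefore determines its initial side, the interval $I_k$ of its first meeting with $q$, and whether this meeting takes place before $t$.

If the line is incoming and $k<k_t$, let $G^+$ and $G^-$ be the supremum and the infimum of $\phi(\tau,v,[u])$ over $\tau\in I_k$ and $|u-b_k|\le e_k$. In all remaining cases set $G^\pm=0$. Then $G^-\le P^q_t\phi\le G^+$.

For a line outside $Z$ that first meets $q$ during $I_k$, the truncation of $u$ gives
$$G^+-G^-\le Ch+C\min(1,e_k)\,\mathbf 1\{|b_k|\le2R+e_k\}.$$
The lines that meet $q$ lie in a fixed bounded set. Consequently,
$$\int(G^+-G^-)\,dz\le C|Z|+Ch+C\sum_kh\,(3R+e_k)\min(1,e_k).$$
By (A.1), the right side tends to zero uniformly in the code. ∎
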